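# A counterexample to Guedj's conjecture on cohomologically hyperbolic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guedj conjectured in 2005 that a meromorphic map with one strictly largest dynamical degree $d_s$ has an invariant measure of entropy $\log d_s$, which charges no hypersurface and describes the distribution of saddle points. We disprove the conjecture in every dimension $k\ge3$ and for every $2\le s\le k-1$. For $s\le k-2$ the counterexamples are birational. In dimension three we obtain maps with no measure of maximal entropy at all. The main tool is a localized form of the Dinh–Sibony regularization argument for bounding entropy, which is stable under perturbation of the map.

## 1. Introduction

Let $F$ be a dominant meromorphic self-map of a compact Kähler manifold of dimension $k$, with dynamical degrees $d_0,\dots,d_k$. An *invariant measure* is a Borel probability measure $\mu$ that gives no mass to the indeterminacy set $I(F)$ and satisfies $F_*\mu=\mu$. Topological entropy is defined using separated orbits that avoid $I(F)$. Dinh and Sibony [DS] proved that
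$$h_{\rm top}(F)\le\log\max_j d_j.\tag{1}$$
The map is *cohomologically hyperbolic of index $s$* if $d_s>d_j$ for all $j\ne s$.

**Conjecture** (Guedj [G1, Conjecture 3.2], [G3]). *Such a map has an invariant measure $\mu$ that gives no mass to hypersurfaces and has the following properties.*

1. *It is the unique measure of maximal entropy, and $h_\mu(F)=h_{\rm top}(F)=\log d_s$.*
2. *It is mixing and hyperbolic, with explicit bounds on its Lyapunov exponents.*
3. *There are about $d_s^n$ saddle points of period $n$ with $s$ expanding directions, and they equidistribute to $\mu$.*

### Previous results

The conjecture holds for $s=k$ [BrD, G2, DNT], for Hénon maps [BLS], and for automorphisms of projective surfaces [C].

For $s<k$, measures of entropy $\log d_s$ have been constructed under energy conditions on the indeterminacy orbits by Bedford–Diller and Dujardin [BD, Du], Diller–Dujardin–Guedj [DDG], and De Thélin–Vigny [dTV]. These conditions hold for large classes of birational maps over number fields [JR, GV]. Xie [X] proved that periodic points of cohomologically hyperbolic rational maps are Zariski dense.

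Most recently, Luo and Zhou [LZ] studied *adapted* measures, those that integrate the logarithm of the distance to the indeterminacy and critical sets. Assume that $F^n$ has at most $d_s^n+o(d_s^n)$ isolated fixed points. They proved that an adapted measure of entropy $\log d_s$, *if one exists*, is unique among adapted measures, has a Bernoulli natural extension, and describes the periodic points. Existence remained open.

In the negative direction, (1) can be strict for maps that are not cohomologically hyperbolic [G1]. Favre [Fa] and Buff [Bu] showed that the energy conditions can fail for birational surface maps. Their examples obstruct particular constructions, but do not exclude a measure of maximal entropy.

### New results

Put $\lambda=1+\sqrt2$. For $\tau$ in the unit circle $S^1$, consider the rational self-map of $(\mathbb P^1)^3$
$$F_\tau(x,y,z)=\Big(y,\ \tau x\,\frac{(1+y)^2}{1-y},\ xz^2\Big).$$

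**Theorem A.** *There is a dense $G_\delta$ set $\mathcal G\subset S^1$ such that the following hold for every $\tau\in\mathcal G$.*

*(a) The dynamical degrees of $F_\tau$ are $1,\lambda,2\lambda,2$. Thus $F_\tau$ is cohomologically hyperbolic of index $2$.*

*(b) Every invariant measure $\mu$ satisfies $h_\mu(F_\tau)<\log(2\lambda)$.*

*(c) $\sup_\mu h_\mu(F_\tau)=h_{\rm top}(F_\tau)=\log(2\lambda)$. Hence $F_\tau$ has no measure of maximal entropy.*

*(d) There are integers $n_i\to\infty$ and sets of at least $(1-o(1))(2\lambda)^{n_i}$ saddle fixed points of $F_\tau^{n_i}$, each with two expanding directions, on which $|z|\to\infty$ uniformly.*

**Theorem B.** *Let $k\ge3$ and $2\le s\le k-1$. There is a cohomologically hyperbolic rational self-map $F$ of $\mathbb P^k$ of index $s$ such that every invariant measure giving no mass to hypersurfaces has entropy strictly less than $\log d_s(F)$. The same holds on every smooth projective birational model. If $s\le k-2$, then $F$ can be chosen birational.*

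### Method

The map $F_\tau$ is a skew product over a birational surface map $f_\tau$. Recurrence of the coordinate $z$ forces the series $\sum 2^{-j}\log|x\circ f_\tau^j|$ to converge almost everywhere. We show that for generic $\tau$ this convergence is incompatible with the base having entropy $\log\lambda$.

The proof adapts the method of [DS]. There, truncating a quasi-plurisubharmonic potential replaces a singular current by smooth closed forms of controlled mass. Pull-backs can then be estimated in cohomology, and Gromov's volume argument [Gr] gives (1). We truncate a potential attached to a *nearby map of smaller degree growth*. Along orbit segments where the truncation is inactive, $f_\tau$ obeys the smaller bound of that nearby map. Since the base is a surface, we only need this in bidegree $(1,1)$.

The use of a rotation on an invariant curve is due to Favre [Fa]. The Baire argument around parameters where the degree drops follows Buff [Bu].

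## 2. Ergodic preliminaries

We use freely that the entropy of a measure is the average of the entropies of its ergodic components. We also use the Ledrappier–Walters formula [LW]: if $\pi$ is a factor map between continuous self-maps $T,S$ of compact metric spaces, and $\nu$ is $S$-invariant, then
$$\sup_{\pi_*\mu=\nu}h_\mu(T)=h_\nu(S)+\int h_{\rm top}(T,\pi^{-1}p)\,d\nu(p).\tag{2}$$

**Lemma 2.1.** *Let $T$ preserve a probability measure, and let $\phi$ be a finite measurable function. If $\phi\circ T-\phi$ is bounded above by an integrable function, then $\phi\circ T^n/n\to0$ almost everywhere.*

*Proof.* By Birkhoff's theorem, $(\phi\circ T^n-\phi)/n$ converges almost everywhere in $[-\infty,\infty)$. By invariance it tends to $0$ in probability. ∎

The next lemma is a standard form of Katok's entropy estimate.

**Lemma 2.2.** *Let $T$ be a Borel self-map of a Borel subset of a compact metric space. Let $\nu$ be an ergodic invariant measure, and let $0\le h<h_\nu(T)$. There is $\rho\in(0,1]$ such that, for every $c>0$ and all large $n$, each set $E$ with $\nu(E)\ge c$ contains at least $e^{nh}$ points that are $(n,\rho)$-separated.*

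*Proof.* Choose $\varepsilon>0$ and a finite partition $\xi$ with null boundaries such that $h_\nu(T,\xi)>h+3\varepsilon$. Let $U$ be the set of points within distance $\rho$ of an atom other than their own. For small $\rho$ we have $\nu(U)\log|\xi|<\varepsilon$.

Let $G_n$ consist of the points whose $n$-cylinder has measure at most $e^{-n(h+2\varepsilon)}$ and which visit $U$ at most $\varepsilon n/\log|\xi|$ times before time $n$. The Shannon–McMillan–Breiman and Birkhoff theorems give $\nu(G_n)\to1$.

An $(n,\rho)$-Bowen ball centred in $G_n$ meets at most $e^{\varepsilon n}$ cylinders. Its intersection with $G_n$ therefore has measure at most $e^{-n(h+\varepsilon)}$. For large $n$, a maximal separated subset of $E\cap G_n$ thus has at least $(c/2)e^{n(h+\varepsilon)}\ge e^{nh}$ points. ∎

In particular, $h_\mu\le h_{\rm top}$ for meromorphic maps.

## 3. The surface maps

Let $X=\mathbb P^1\times\mathbb P^1$, with the product of the spherical metrics $|dx|/(1+|x|^2)$. Define
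$$R(y)=\frac{(1+y)^2}{1-y},\qquad f_\tau(x,y)=(y,\tau xR(y)).$$
This map is birational. We write $f=f_\tau$ when $\tau$ is fixed, and $f^n(p)=(x_n,x_{n+1})$. Thus
$$x_{n+1}(1-x_n)=\tau x_{n-1}(1+x_n)^2.\tag{3}$$
The indeterminacy set is $I(f)=\{(0,1),(0,\infty),(\infty,-1)\}$. The contracted curves are $y=-1$, $y=1$ and $y=\infty$. Their images are $(-1,0)$, $(1,\infty)$ and $(\infty,\infty)$, and these three points form $I(f^{-1})$.

Call $\tau$ *resonant* if $\tau^n=-1$ for some $n\ge1$. Resonant parameters form a countable dense subset of $S^1$.

**Lemma 3.1.** *If $\tau$ is not resonant, then $f_\tau$ is algebraically stable and $d_1(f_\tau)=\lambda$. If $\tau$ is resonant, there is $\lambda_0<\lambda$ such that the bidegree of the rational function $x_n$ is $O(\lambda_0^n)$.*

*Proof.* Let $M_n$ be the matrix whose rows are the bidegrees of $x_n$ and $x_{n+1}$. Then $M_{n+m}\le M_nM_m$ entrywise. The matrix $M_1=\begin{pmatrix}0&1\\1&2\end{pmatrix}$ has spectral radius $\lambda$.

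The point $(1,\infty)$ maps to the fixed point $(\infty,\infty)$. The remaining point of $I(f^{-1})$ has the orbit
$$(-1,0)\mapsto(0,-\tau)\mapsto(-\tau,0)\mapsto(0,-\tau^2)\mapsto\cdots.\tag{4}$$
If $\tau$ is not resonant, no contracted curve ever lands in $I(f)$. By the stability criterion of [DF], $M_n=M_1^n$ for all $n$.

Otherwise, let $n_0$ be minimal with $\tau^{n_0}=-1$, and put $n=2n_0+1$. Write $x_j=P_j/Q_j$ with coprime bihomogeneous forms. Then
$$x_{n+1}=\frac{\tau P_{n-1}(Q_n+P_n)^2}{Q_{n-1}Q_n(Q_n-P_n)}.$$
By (4), $x_{n-1}\equiv0$ and $x_n\equiv1$ on the line $y=-1$. So this numerator and denominator have a common factor. Hence $M_n\le M_1^n$ and $M_n\ne M_1^n$. All entries of $M_1^n$ are positive, so by Perron–Frobenius the spectral radius of $M_n$ is less than $\lambda^n$. Submultiplicativity finishes the proof. ∎

Let $Y_\tau$ be the set of points whose full orbit is defined and stays in $(\mathbb C^*)^2$. Its complement is a countable union of curves, and $f$ is a bijection of $Y_\tau$. Since $f$ is injective off its contracted curves, every invariant measure carried by $(\mathbb C^*)^2$ is carried by $Y_\tau$.

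**Lemma 3.2.** *Every invariant measure on $Y_\tau$ is carried by $\{|x|,|y|\le100\}$.*

*Proof.* By Poincaré recurrence, it suffices to show that a point of $Y_\tau$ with $|x_0|>100$ is not recurrent in both time directions. We have $|R(y)|\ge|y|-3$ for all $y$, and $|R(y)|\le e^{4|y|}$ for $|y|\le1/10$.

If $|x_1|\ge5$, induction gives $|x_{n+1}|\ge2|x_{n-1}|$ for all $n\ge1$, so the forward orbit escapes.

If $|x_1|<5$, then $|x_{-1}|<5/97<1/10$. Backward induction in (3) gives
$$|x_{-2n-1}|\le\frac{2^{-n}}{10},\qquad |x_{-2n}|\ge100\exp\Big(-\frac4{10}\sum_{i=0}^{n-1}2^{-i}\Big)>5.$$
So the backward orbit leaves every compact subset of $(\mathbb C^*)^2$. ∎

For $x\in\mathbb C^*$, $p\in Y_\tau$ and $\alpha>1$, put
$$\ell(x)=1+\tfrac12\log(1+|x|^{-2}),\qquad H_\alpha(p)=\sum_{j\ge0}\alpha^{-j}\ell(x_j),\qquad H=H_2.$$
The function $\ell$ is at least $1$, differs from $\log^+(1/|x|)$ by at most $2$, and is $1$-Lipschitz as a function of $\log|x|$.

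**Lemma 3.3.** *Let $\nu$ be an invariant measure on $Y_\tau$. If $H_\alpha<\infty$ almost everywhere for some $\alpha>1$, then almost everywhere $\log\ell(x_n)=o(n)$ as $n\to+\infty$. In particular $H<\infty$ almost everywhere.*

*Proof.* Since $H_\alpha\circ f\le\alpha H_\alpha$, Lemma 2.1 applies to $\log H_\alpha$. Moreover, $1\le\ell(x_n)\le H_\alpha\circ f^n$. ∎

Let $\omega_x=dd^c\frac12\log(1+|x|^2)$ and $\omega_y$ be the Fubini–Study forms of the two factors. Put
$$\omega=\omega_x+\lambda\omega_y,\qquad \omega[u]=\omega+dd^cu.$$
Define
$$\gamma=\frac12\log\frac{|x|^2|1+y|^4+|1-y|^2}{(1+|x|^2)(1+|y|^2)^2}-c_0,$$
where $c_0$ is chosen so that $\gamma\le0$. The function $\gamma:X\to[-\infty,0]$ is continuous, is smooth off $I(f)$, and equals $-\infty$ on $I(f)$. Since $1+2\lambda=\lambda^2$, for every $\tau\in S^1$ we have
$$f_\tau^*\omega=\omega_y+\lambda(\omega_x+2\omega_y+dd^c\gamma)=\lambda\,\omega[\gamma]\quad\text{off }I(f).\tag{5}$$
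Since $\max(|1+y|,|1-y|)\ge1$, there is a constant $C_1>0$ such that
$$\gamma(x,y)\ge-C_1\ell(x)\quad\text{for }0<|x|\le300,\ |y|\le300.\tag{6}$$

Finally, let $\Gamma_n(\tau)\subset(\mathbb C^*)^{n+2}$ be the set of strings $(x_0,\dots,x_{n+1})$ that satisfy (3) at the indices $1,\dots,n$. In such a string $x_1,\dots,x_n\ne\pm1$, so (3) can be solved in both directions. Hence $\Gamma_n(\tau)$ is a closed smooth complex surface in $(\mathbb C^*)^{n+2}$, and each map
$$p_t=(x_t,x_{t+1}):\Gamma_n(\tau)\to X,\qquad0\le t\le n,$$
is an open embedding.

## 4. A localized entropy bound

This section proves the main estimate.

**Proposition 4.1.** *Let $\tau_0$ be resonant and let $B\ge2$. There is a neighbourhood $V$ of $\tau_0$ in $S^1$ with the following property. If $\tau\in V$ and $\nu$ is an ergodic measure on $Y_\tau$ with $\nu\{H\le B\}\ge1/B$, then $h_\nu(f_\tau)<\log\lambda$.*

### 4.1. Regularized pull-backs

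As in [DS, §3], fix a smooth convex function $\chi$ with $\chi(t)=0$ for $t\le-1$ and $\chi(t)=t$ for $t\ge1$. Then $0\le\chi'\le1$. For $A\ge1$ put $\chi_A(t)=\chi(t+A)-A$. If $\psi$ is smooth and $\omega[\psi]\ge0$, then
$$\omega[\chi_A\circ\psi]=(1-\chi_A')\,\omega+\chi_A'\,\omega[\psi]+\chi_A''\,d\psi\wedge d^c\psi\ge0.\tag{7}$$
Let $\mathcal P$ be the set of smooth functions $u\le0$ on $X$ with $\omega[u]\ge0$.

**Lemma 4.2.** *Let $\eta:X\to[-\infty,0]$ be continuous, and smooth where it is finite. Let $A,D\ge1$. Let $g:\{\eta>-A-2\}\to X$ be holomorphic, with $g^*\omega\le D\,\omega[\eta]$. For $u\in\mathcal P$, put $\psi=\eta+D^{-1}u\circ g$. Then there is $u'\in\mathcal P$ such that*
$$u'=\psi\quad\text{and}\quad g^*\omega[u]\le D\,\omega[u']\qquad\text{on }\{\psi>1-A\}.$$

*Proof.* On the domain of $g$ we have $D\,\omega[\psi]\ge g^*\omega[u]\ge0$ and $\psi\le\eta\le0$. Put $u'=\chi_A\circ\psi$ there. This function equals $-A$ wherever $\eta<-A-1$, so it extends smoothly to $X$ by that constant. By (7), $u'\in\mathcal P$. Finally, $\chi_A(t)=t$ for $t\ge1-A$. ∎

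We call $A$ the *level* of the truncation. Note that $D$ may be far smaller than the degree of a rational extension of $g$ to $X$.

Let $\sigma(x)=\frac i2\,dx\wedge d\bar x/|x|^2$ be the flat Kähler form of $\mathbb C^*$.

**Lemma 4.3.** *There is a constant $C_2$ such that for each $L\ge1$ there is $u_*\in\mathcal P$ with $u_*\ge-2$ and*
$$\sigma(x)+\sigma(y)\le C_2L^2\,\omega[u_*]$$
*at all points where $|x|,|y|\le300$ and $\ell(x),\ell(y)\le L$.*

*Proof.* On $\mathbb P^1\setminus\{0\}$ we have $\omega_x+dd^c(1-\ell)=0$. As in (7), the function $\phi=\chi_{L+1}\circ(1-\ell)$ is smooth on $\mathbb P^1$, with $\phi\le0$ and $dd^c\phi\ge-\omega_x$. So $w=e^{\phi/L}-1$ satisfies $-1\le w\le0$ and
$$\omega_x+dd^cw\ge L^{-2}e^{\phi/L}\,d\phi\wedge d^c\phi.$$
Where $\ell\le L$, we have $e^{\phi/L}\ge e^{-1}$ and $d\phi=(1+|x|^2)^{-1}d\log|x|$. Take $u_*=w(x)+w(y)$. ∎

### 4.2. Choice of constants

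Fix $\tau_0$ and $B$. We choose, in this order, a block length $m$, a potential $\gamma_0$, a level $A$, and the neighbourhood $V$.

*The block length.* Write $x_j=P_j/Q_j$ in lowest terms for the parameter $\tau_0$. Off the indeterminacy set,
$$(f_{\tau_0}^m)^*\omega=a\,\omega_x+b\,\omega_y+dd^cv,$$
where $v=\log\|(P_m,Q_m)\|+\lambda\log\|(P_{m+1},Q_{m+1})\|$, with Fubini–Study norms. By Lemma 3.1, $a,b=O(\lambda_0^m)$. Choose $\theta$ with $\max(2,\lambda_0)<\theta<\lambda$. Then fix $m$ so large that $D=\theta^m$ and $\kappa=D/\lambda^m$ satisfy
$$D\ge\max(a,b)+2,\qquad\kappa^{1/(2B)}\le\tfrac14.\tag{8}$$

*The potential.* The set $U=p_0(\Gamma_m(\tau_0))$ is obtained from $(\mathbb C^*)^2$ by successively removing the curves $x_j^2=1$, for $1\le j\le m$. So $X\setminus U$ is the zero set of a bihomogeneous form $Z$. Choose $\epsilon>0$ with $\epsilon\,dd^c\log\|Z\|\ge-\omega$. Put
$$\gamma_0=D^{-1}(v+\epsilon\log\|Z\|)-c_1,$$
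where $c_1$ is chosen so that $\gamma_0\le0$. Then $\gamma_0:X\to[-\infty,0]$ is continuous, is smooth on $U$, and equals $-\infty$ off $U$. By (8),
$$D\,\omega[\gamma_0]\ge(f_{\tau_0}^m)^*\omega+\omega\quad\text{on }U.\tag{9}$$

*The level.* Consider the set of pairs $(\tau,\mathbf x)$ with $\tau\in S^1$, $\mathbf x\in\Gamma_m(\tau)$, and
$$|x_j|\le300,\qquad\ell(x_j)\le2^{m+2}B\qquad(0\le j\le m+1).\tag{10}$$
This set is compact, and $\gamma_0\circ p_0$ is finite on its fibre over $\tau_0$. Hence there are $M\ge1$ and a neighbourhood $V$ of $\tau_0$ such that
$$\gamma_0(p_0(\mathbf x))\ge-M\quad\text{whenever }\tau\in V\text{ and }\mathbf x\in\Gamma_m(\tau)\text{ satisfies (10)}.\tag{11}$$
Put $A=2M+2C_1B+2$.

*The neighbourhood.* The set $\{\gamma_0\ge-A-2\}$ is a compact subset of $U$. As $\tau\to\tau_0$, the maps $f_\tau^m$ are holomorphic on a fixed neighbourhood of it and converge uniformly there to $f_{\tau_0}^m$. By (9), we can shrink $V$ so that
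$$(f_\tau^m)^*\omega\le D\,\omega[\gamma_0]\quad\text{on }\{\gamma_0>-A-2\},\ \text{for all }\tau\in V.\tag{12}$$

For the rest of this section, fix $\tau\in V$.

### 4.3. The volume estimate

Let $n$ be a multiple of $m$, let $J\subset\{0,m,\dots,n-m\}$, and let $L\ge1$. On $\Gamma_n(\tau)$ define
$$S_t=\sum_{r=t}^{n+1}2^{t-r}\ell(x_r),\qquad\Omega=\sum_{r=0}^{n+1}\sigma(x_r).$$
Let $W=W(J,L)\subset\Gamma_n(\tau)$ be the set where
$$|x_r|\le300\ \text{ and }\ \ell(x_r)\le L\ \text{ for all }r,\qquad S_t\le2B\ \text{ for all }t\in J.$$

**Lemma 4.4.** *There is a constant $C$, independent of $n$, $J$ and $L$, such that*
$$\int_W\Omega^2\le Cn^2L^4\lambda^n\kappa^{|J|}.$$

*Proof.* Take $u_*$ from Lemma 4.3. On $W$ we have $\Omega\le C_2L^2\sum_{t=0}^np_t^*\omega[u_*]$. It therefore suffices to prove, for $0\le i\le j\le n$, that
$$\int_Wp_i^*\omega[u_*]\wedge p_j^*\omega[u_*]\le\kappa^{-2}\lambda^n\kappa^{|J|}\int_X\omega^2.\tag{13}$$

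Cut $[i,j]$ into steps. The *long steps* are the intervals $[t,t+m]\subset[i,j]$ with $t\in J$. The rest of $[i,j]$ is cut into *unit steps*. Let $q$ be the number of long steps.

Put $u_j=u_*$. Going backwards, for each step $[t,t']$ we obtain $u_t\in\mathcal P$ from $u_{t'}$ by Lemma 4.2.

- For a unit step we use (5), with $\psi_t=\gamma+\lambda^{-1}u_{t'}\circ f$ and level $2M+2C_1L+2$.
- For a long step we use (12), with $\psi_t=\gamma_0+D^{-1}u_{t'}\circ f^m$ and level $A$.

We claim that, at every point of $W$, all these truncations are inactive and
$$u_t(p_t)\ge-2M-C_1S_t\tag{14}$$
at each endpoint $t$ of a step. We argue by descending induction. For $t=j$, (14) holds because $u_*\ge-2$.

For a unit step, (6) and $\lambda>2$ give
$$\psi_t(p_t)\ge-C_1\ell(x_t)-\tfrac12(2M+C_1S_{t+1})\ge-2M-C_1S_t.$$
In this case we use the bound $S_t\le2L$.

For a long step we have $S_t\le2B$, so the string $(x_t,\dots,x_{t+m+1})$ satisfies (10). By (11) and $D\ge2^m$,
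$$\psi_t(p_t)\ge-M-2^{-m}(2M+C_1S_{t+m})\ge-2M-C_1S_t.$$

In both cases $\psi_t(p_t)\ge2-A'$, where $A'$ is the level used in that step. Thus $u_t=\psi_t$ near $p_t$, which proves the claim.

Lemma 4.2 now gives, on $W$,
$$p_{t+1}^*\omega[u_{t+1}]\le\lambda\,p_t^*\omega[u_t]\qquad\text{and}\qquad p_{t+m}^*\omega[u_{t+m}]\le\kappa\lambda^m\,p_t^*\omega[u_t]$$
for unit steps and long steps respectively. Hence $p_j^*\omega[u_*]\le\lambda^{j-i}\kappa^q\,p_i^*\omega[u_i]$ on $W$. The map $p_i$ is injective, and $\omega[u_*]$ and $\omega[u_i]$ are smooth and semipositive on all of $X$. So the left side of (13) is at most
$$\lambda^{j-i}\kappa^q\int_X\omega[u_*]\wedge\omega[u_i]=\lambda^{j-i}\kappa^q\int_X\omega^2.$$

It remains to compare exponents. At most two blocks $[t,t+m]$ with $t\in J$ contain $i$ or $j$ in their interior. Let $q'$ count the blocks with $t\in J$ whose interior is disjoint from $[i,j]$. Then $|J|\le q+q'+2$, and
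$$\lambda^{n-(j-i)}\kappa^{q'}\ge(\lambda^m\kappa)^{q'}=D^{q'}\ge1.$$
Therefore $\lambda^{j-i}\kappa^q\le\lambda^n\kappa^{q+q'}\le\kappa^{-2}\lambda^n\kappa^{|J|}$. This proves (13). ∎

### 4.4. Proof of Proposition 4.1

Let $\nu$ be as in the proposition. We may assume $h_\nu(f)>0$. Fix $0\le h<h_\nu(f)$ and $\varepsilon>0$, and take $\rho$ from Lemma 2.2.

The set $\{H<\infty\}$ is invariant and has positive measure, so it has full measure. By Lemma 3.3, $\log\ell(x_r)=o(r)$ almost everywhere.

For $n$ a multiple of $m$, put
$$J(p)=\{t\in\{0,m,\dots,n-m\}:H(f^tp)\le B\}.$$
The function $m|J(p)|/n$ takes values in $[0,1]$ and has mean at least $1/B$. So it is at least $1/(2B)$ on a set of measure at least $1/(2B)$. Together with Lemma 3.2, this shows that for large $n$ the conditions
$$|J(p)|\ge\frac n{2Bm},\qquad|x_r|\le100,\quad\ell(x_r)\le e^{\varepsilon n}\quad(0\le r\le n+1)$$
hold on a set of measure at least $1/(4B)$.

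By Lemma 2.2, this set contains at least $e^{nh}$ points that are $(n,\rho)$-separated. At least $2^{-n/m}e^{nh}$ of them have the same set $J(p)=J$. Regard these as points of $\Gamma_n(\tau)$, and consider the balls of radius $\rho/2$ around them in the flat metric of $(\mathbb C^*)^{n+2}$.

- The balls are disjoint, because the flat metric dominates the spherical metric in each coordinate.
- Their intersections with $\Gamma_n(\tau)$ lie in $W(J,2e^{\varepsilon n})$. Indeed, within a ball each $\log|x_r|$ differs from its value at the centre by at most $1/2$. So $|x_r|\le300$, and $\ell(x_r)$ is at most doubled.
- Each ball is Euclidean in logarithmic coordinates. By Lelong's inequality, the integral of $\Omega^2$ over its intersection with $\Gamma_n(\tau)$ is at least $\pi^2(\rho/2)^4$.

Lemma 4.4 and (8) now give
$$\pi^2(\rho/2)^4\,2^{-n/m}e^{nh}\le16\,Cn^2e^{4\varepsilon n}\lambda^n4^{-n/m}.$$
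Let $n\to\infty$, then $\varepsilon\to0$ and $h\to h_\nu(f)$. We obtain
$$h_\nu(f)\le\log\lambda-\frac{\log2}m.\qquad∎$$

For each integer $B\ge2$, let $O_B$ be the union over all resonant $\tau_0$ of the neighbourhoods $V$, taken open. This is an open dense subset of $S^1$. Let $\mathcal G_0$ be the set of nonresonant parameters in $\bigcap_BO_B$. It is a dense $G_\delta$ set.

**Corollary 4.5.** *Let $\tau\in\mathcal G_0$, and let $\nu$ be an invariant measure on $Y_\tau$. If $H_\alpha<\infty$ almost everywhere for some $\alpha>1$, then $h_\nu(f_\tau)<\log\lambda$.*

*Proof.* By Lemma 3.3, $H<\infty$ almost everywhere. So almost every ergodic component gives mass at least $1/B$ to $\{H\le B\}$ for some $B$. By Proposition 4.1, almost every component has entropy less than $\log\lambda$. The same is then true of their average. ∎

## 5. Proof of Theorem B and of Theorem A(a),(b)

Fix $\tau\in\mathcal G_0$, $k\ge3$ and $2\le s\le k-1$.

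**The maps.** Choose an integer matrix $N$ of size $k-2$ whose eigenvalues are real, positive and different from $1$, with exactly $s-1$ of them greater than $1$.

If $s=k-1$, take $N=2\,\mathrm{Id}$. If $s\le k-2$, we can take $N\in\mathrm{SL}_{k-2}(\mathbb Z)$. Indeed, by Dirichlet's unit theorem, a totally real field of degree $k-2$ has a unit with $s-1$ real embeddings of modulus greater than $1$ and all the others of modulus less than $1$. Let $N$ be multiplication by the square of this unit on the ring of integers.

Let $\Lambda$ be the product of the eigenvalues greater than $1$. Let $w$ be a real left eigenvector for an eigenvalue $\alpha>1$. After permuting coordinates and rescaling $w$, we may assume $w_1=1$. With $z^{N_i}=\prod_jz_j^{N_{ij}}$, define
$$F(x,y,z)=\big(f_\tau(x,y),\ xz^{N_1},\ z^{N_2},\dots,z^{N_{k-2}}\big)$$
on $X\times(\mathbb P^1)^{k-2}$. This map is birational when $\det N=1$. For $k=3$ it is $F_\tau$.

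**Dynamical degrees.** The product formula of Dinh and Nguyên [DN] states that
$$d_j(F)=\max_i\,d_i(f_\tau)\,d_{j-i}(F|\pi),$$
where the $d_r(F|\pi)$ are the dynamical degrees relative to the projection $\pi$ to $X$.

On a general fibre, $F^n$ is the monomial map with matrix $N^n$ followed by a torus translation. Translations act trivially on cohomology. So $d_r(F|\pi)$ is the $r$-th dynamical degree of the monomial map, which is the product of the $r$ largest eigenvalues of $N$ [FW, L]. These products have a unique maximum $\Lambda$, at $r=s-1$.

The degrees of $f_\tau$ are $1,\lambda,1$. Hence $F$ is cohomologically hyperbolic of index $s$, with $d_s(F)=\lambda\Lambda$. For $k=3$ the degrees are $1,\lambda,2\lambda,2$, which proves Theorem A(a).

**Lemma 5.1.** *Every invariant measure $\mu$ carried by $Y_\tau\times(\mathbb C^*)^{k-2}$ satisfies $h_\mu(F)<\log(\lambda\Lambda)$.*

*Proof.* Put $\nu=\pi_*\mu$, $\mathbf t=(\log|z_i|)_i$ and $\zeta=w\cdot\mathbf t$. Then $\zeta\circ F=\alpha\zeta+\log|x|$, so
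$$\alpha^{-n}\,\zeta\circ F^n=\zeta+\sum_{j=0}^{n-1}\alpha^{-j-1}\log|x_j|.\tag{15}$$
By invariance, the left side tends to $0$ in probability. By Lemma 3.2, $\log|x_j|\le\log100$, so the right side converges almost everywhere in $[-\infty,\infty)$. Its limit is therefore $0$, and the series has a finite sum. Thus $H_\alpha<\infty$ almost everywhere. Corollary 4.5 gives $h_\nu(f)<\log\lambda$.

It remains to show that $h_\mu(F)\le h_\nu(f)+\log\Lambda$. Since $f$ is invertible on $Y_\tau$, the relatively independent self-joining of $\mu$ over $\nu$ is invariant. For two points in the same fibre, the difference $\mathbf t-\mathbf t'$ evolves by $N$. Its law is therefore an $N$-invariant probability measure on $\mathbb R^{k-2}$. As $N$ is hyperbolic, this law is the Dirac mass at $0$. So $\mathbf t$ is almost everywhere a function of the base point.

Write $\mathbb T=\mathbb R/2\pi\mathbb Z$. It follows that the map
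$$(p,z)\mapsto\big((x_j,\arg x_j)_{j\in\mathbb Z},\ \arg z\big)\in(\mathbb P^1\times\mathbb T)^{\mathbb Z}\times\mathbb T^{k-2}$$
is injective on a set of full measure. It conjugates $F$ to a continuous skew product over the shift, with fibre maps $\vartheta\mapsto N\vartheta+(\arg x_0,0,\dots,0)$. Translations are isometries, so the Bowen metrics on each fibre are those of the toral endomorphism $N$. The entropy of that endomorphism is $\log\Lambda$. Formula (2) gives the required inequality. ∎

**Proof of Theorem B.** A measure that gives no mass to hypersurfaces is carried by $Y_\tau\times(\mathbb C^*)^{k-2}$, so Lemma 5.1 applies. On a projective variety, such a measure gives no mass to any proper subvariety. Birational conjugacies therefore transport these measures and preserve their entropy. They also preserve dynamical degrees [DS]. So the conclusion holds on every smooth projective model, including $\mathbb P^k$. ∎

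**Proof of Theorem A(b).** We may assume that $\mu$ is ergodic. The sets $\{z=0\}$ and $\{z=\infty\}$ are forward invariant off $I(F_\tau)$. If $\mu$ is carried by one of them, it is isomorphic to an invariant measure of $f_\tau$. Then $h_\mu\le\log\lambda$ by (1).

Otherwise $z\in\mathbb C^*$ almost everywhere. By invariance $xz^2\in\mathbb C^*$, and hence $x\in\mathbb C^*$, almost everywhere. The same then holds for $y=x\circ F_\tau$. So $\mu$ is carried by $Y_\tau\times\mathbb C^*$, and Lemma 5.1 applies. ∎

This already disproves the conjecture.

## 6. Proof of Theorem A(c),(d)

Let $\mathcal D$ be the set of $\tau\in S^1$ such that
$$\sum_{n\ge1}\lambda^{-n}\big|\log|1+\tau^n|\big|<\infty.$$
The sum is integrable over $S^1$, so $\mathcal D$ has full Lebesgue measure and is dense. For $\tau\in\mathcal D$ the map $f=f_\tau$ is algebraically stable. By (4), it satisfies the Bedford–Diller condition
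$$\sum_{n\ge0}\lambda^{-n}\big|\log\operatorname{dist}\big(f^n(I(f^{-1})),I(f)\big)\big|<\infty.$$
Under this condition there is an invariant measure $\nu_\tau$ with the following properties.

- By [BD], it is mixing, charges no curve, and integrates $\log\operatorname{dist}(\cdot,I(f)\cup I(f^{-1}))$. It has one positive and one negative Lyapunov exponent.
- By [Du, Theorems 1 and 2], it has entropy $\log\lambda$. Moreover, there are sets $\mathcal S_n$ of saddle fixed points of $f^n$ such that $\lambda^{-n}\sum_{p\in\mathcal S_n}\delta_p\to\nu_\tau$.

We transfer information from these parameters to generic ones. The first step is Katok's horseshoe construction. We include the argument because $f$ has singularities.

**Lemma 6.1.** *Let $\tau\in\mathcal D$ and $0<h<\log\lambda$. For all $\tau'$ near $\tau$, the set $Y_{\tau'}$ contains a compact $f_{\tau'}$-invariant set of topological entropy at least $h$.*

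*Proof.* Write $\nu=\nu_\tau$, and take $\rho$ from Lemma 2.2.

*Charts.* By (3) and Lemma 3.2, almost everywhere
$$|x||1+y|^2\le100|1-y|,\qquad|y||1-x|\le100|1+x|^2.$$
Hence $|1-y|$ and $|1+x|$ are bounded below by constant multiples of the distances to $(0,1)$ and $(-1,0)$ respectively. By invariance, $\log|1\pm y|\in L^1(\nu)$. Consequently $\log\|(Df)^{\pm1}\|\in L^1(\nu)$ in the Euclidean coordinates of $\mathbb C^2$. Moreover,
$$\log|xy|\circ f-\log|xy|=\log|R(y)|\in L^1(\nu).$$
Apply Lemma 2.1 to $f$ and $f^{-1}$. Since $|x|,|y|\le100$, the function
$$\delta(p)=\min(1,|x|,|y|,|1+y|,|1-y|)$$
satisfies $\log\delta(f^np)=o(|n|)$ almost everywhere. Within distance $\delta(p)/2$ of $p$, the second derivatives of $f$ are $O(\delta(p)^{-3})$.

The Oseledets–Pesin reduction theorem and the tempering kernel lemma [KM, §S.2] therefore give the usual Pesin charts. Explicitly, let $\Delta$ be the closed unit bidisc, with the maximum norm. There are $\beta\in(0,1)$ and invertible complex affine maps $\Phi_p$, depending measurably on $p$, such that $\Phi_p(0)=p$, the set $\Phi_p(\Delta)$ lies within $\min(\delta(p),\rho)/4$ of $p$, and
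$$\Phi_{fp}^{-1}\circ f\circ\Phi_p=\operatorname{diag}(a_p,b_p)+e_p,$$
with
$$|a_p|^{-1},|b_p|\le\beta,\qquad\|e_p\|_{C^1(\Delta)}\le\varepsilon_0:=(1-\beta)/6.$$

Choose a set $P$ of positive measure and diameter less than $\rho$ on which the pair $(\Phi_p,\Phi_{fp})$ is nearly constant. We require that replacing $\Phi_p$ by $\Phi_{p'}$, for $p,p'\in P$, changes the map above by at most $\varepsilon_0$ in $C^1(\Delta)$.

*Shadowing.* By mixing and Lemma 2.2, for some large $n$ there is a finite $(n,\rho)$-separated set $E\subset P\cap f^{-n}P$ with $|E|\ge e^{nh}$. Given $(q_i)\in E^{\mathbb Z}$, use the chart $\Phi_{f^jq_i}$ at time $in+j$, for $1\le j\le n$.

Only finitely many transitions between charts occur. So for all $\tau'$ near $\tau$, the map $f_{\tau'}$ read from time $t$ to time $t+1$ has the form $\operatorname{diag}(a_t,b_t)+e_t$, with $|a_t|^{-1},|b_t|\le\beta$ and $\|e_t\|_{C^1}\le3\varepsilon_0$. Writing components with superscripts, the operator
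$$(w_t)_t\longmapsto\Big(a_t^{-1}\big(w^1_{t+1}-e^1_t(w_t)\big),\ \ b_{t-1}w^2_{t-1}+e^2_{t-1}(w_{t-1})\Big)_t$$
maps $\Delta^{\mathbb Z}$ to itself. It is a contraction with ratio at most $\beta+3\varepsilon_0<1$. Its fixed point is an $f_{\tau'}$-orbit that stays in the prescribed charts.

All these orbits lie in a fixed compact subset $Q$ of $\{(x,y)\in\mathbb C^2:xy(1-y^2)\ne0\}$. The points whose full orbit stays in $Q$ form a compact invariant subset $K$ of $Y_{\tau'}$. Two sequences that differ at index $i$ give orbits at distance at least $\rho/2$ at some time $in+j$ with $1\le j<n$. Hence $h_{\rm top}(f_{\tau'}|K)\ge n^{-1}\log|E|\ge h$. ∎

For each integer $B\ge2$ we define two more open dense subsets of $S^1$.

Let $O_B'$ be the interior of the set of $\tau$ for which $Y_\tau$ contains a compact invariant set of entropy greater than $\log\lambda-1/B$. By Lemma 6.1 it contains $\mathcal D$, so it is dense.

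Let $O_B''$ be the set of $\tau$ for which, for some $n\ge B$, the map $f_\tau^n$ has more than $(1-1/B)\lambda^n$ saddle fixed points in $Y_\tau\cap\{H>B\}$. This set is open, because these saddles persist and $H$ varies continuously along their continuations.

To see that $O_B''$ is dense, let $\tau\in\mathcal D\cap O_B$. Since $\nu_\tau$ has entropy $\log\lambda$, Proposition 4.1 gives $\nu_\tau\{H>B\}>1-1/B$. So for large $r$ the open set
$$\Big\{p\in p_0(\Gamma_r(\tau)):\ \sum_{j=0}^r2^{-j}\ell(x_j)>B\Big\}$$
has measure greater than $1-1/B$. For large $n$ it contains more than $(1-1/B)\lambda^n$ points of $\mathcal S_n$. These points lie in $Y_\tau$, because $X\setminus(\mathbb C^*)^2$ is forward invariant off $I(f)$. Thus $O_B''$ contains the dense set $\mathcal D\cap O_B$.

Define the dense $G_\delta$ set
$$\mathcal G=\mathcal G_0\cap\bigcap_{B\ge2}(O_B'\cap O_B''),$$
and fix $\tau\in\mathcal G$. Parts (a) and (b) hold by Section 5.

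**Proof of (c).** Let $K\subset Y_\tau$ be compact and invariant. The function
$$T(p)=-\sum_{j\ge0}2^{-j-1}\log|x_j|$$
is continuous on $K$ and satisfies $T\circ f=2T+\log|x|$. So the set $\{(p,z):p\in K,\ \log|z|=T(p)\}$ is compact and $F_\tau$-invariant. The fibre maps are angle doubling followed by a rotation.

By (2) and the variational principle, the supremum of the entropies of measures on this set is $h_{\rm top}(f|K)+\log2$. Since $\tau\in O_B'$ for all $B$, we get $\sup_\mu h_\mu(F_\tau)\ge\log(2\lambda)$. Lemma 2.2 and (1) give
$$\sup_\mu h_\mu(F_\tau)\le h_{\rm top}(F_\tau)\le\log(2\lambda).\qquad∎$$

**Proof of (d).** For each $B$, take the integer $n$ and the saddles $p$ given by $\tau\in O_B''$. On the fibre over $p$, the map $F_\tau^n$ has the form $z\mapsto cz^{2^n}$ with $c\ne0$. It has $2^n-1$ fixed points in $\mathbb C^*$, each with multiplier $2^n$. These are saddles of $F_\tau^n$ with two expanding directions.

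By (15), they satisfy $\log|z|=T(p)$. Lemma 3.2 applies to periodic orbits, and $-\log|x|\ge\ell(x)-6$ for $|x|\le100$. Hence
$$\log|z|\ge\tfrac12H(p)-6>\tfrac B2-6.$$
There are more than $(1-1/B)\lambda^n(2^n-1)$ such points. Let $B\to\infty$. ∎

## 7. What remains open

Together with the known case $s=k$, Theorem B decides the conjecture for every pair $(k,s)$ except $s=1<k$. That case includes surface maps of small topological degree. Theorem A does not contradict the weaker assertion that $h_{\rm top}=\log d_s$ for all cohomologically hyperbolic maps.

For $\tau\in\mathcal D$, the proof of Lemma 6.1 shows that $H<\infty$ almost everywhere for $\nu_\tau$. So $\mathcal G_0\cap\mathcal D=\emptyset$ by Corollary 4.5. By Liouville's inequality, every nonresonant algebraic $\tau\in S^1$ lies in $\mathcal D$. Our parameters are therefore transcendental, and the conjecture may still hold for maps defined over number fields.
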